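# Savin's theorem for nonlocal Allen–Cahn equations with general kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that asymptotically flat minimizers of the nonlocal Allen–Cahn equation are one-dimensional for two classes of operators. The first consists of anisotropic stable operators of order $2s\ge1$. The second consists of radial operators, which may have rough kernels or finite range, or be of convolution type. De Giorgi's conjecture with the usual limit condition follows in dimensions $n\le8$ for radial kernels, and in dimensions $n\le4$ for all smooth anisotropic stable kernels of order $2s\ge1$. The proof uses no extension problem, monotonicity formula or Harnack inequality.

## 1. Introduction

Let $n\ge2$ and consider
$$Lu+W'(u)=0\ \text{ in }\mathbb R^n,\qquad Lu(x)=\tfrac12\int\big(2u(x)-u(x+y)-u(x-y)\big)K(y)\,dy. \tag{1}$$
Here $0\le W\in C^\infty(\mathbb R)$, $W>0$ in $(-1,1)$, $W(\pm1)=0$ and $W''(\pm1)>0$. A *solution* is a distributional solution $u:\mathbb R^n\to[-1,1]$. The energy is
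$$\mathcal E(u,B)=\tfrac14\iint_{(B^c\times B^c)^c}(u(x)-u(y))^2K(x-y)\,dx\,dy+\int_BW(u).$$
A *minimizer* is a function $u:\mathbb R^n\to[-1,1]$ that, in every ball, has finite and least energy for its exterior values. A function is *1D* if it depends only on $x\cdot\nu$ for some unit vector $\nu$.

We treat two classes of kernels.

**(S) Stable kernels.** $K(y)=a(y/|y|)|y|^{-n-2s}$, where $s\in[\frac12,1)$ and $a$ is even, continuous and positive.

**(R) Radial kernels.** $K\ge0$ is radial and measurable, $\int_{B_1}|y|^2K<\infty$, and both conditions below hold.

* *At infinity:* $K(y)\le C|y|^{-n-2s}$ for $|y|\ge1$, for some $s\in[\frac12,1)$. If $s=\frac12$, also $K(y)\ge c(1+|y|)^{-n-1}$ for all $y$.
* *At the origin:* either **(O1)** $K(y)\ge c|y|^{-n-2\sigma}$ near $0$ for some $\sigma\in(0,1)$; or **(O2)** $K\in BV(\mathbb R^n)$, $K\ge c$ near $0$, and $W''>-\|K\|_{L^1}$ on $[-1,1]$.

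Class (R) contains all radial kernels comparable to that of $(-\Delta)^s$ with $s\ge\frac12$. It also contains truncated, tempered and relativistic fractional Laplacians of every order, and convolution models as in [3].

**Theorem A.** *Let $K$ be in (S) or (R), and let $u$ be a minimizer. Suppose that $u(R_kx)\to\operatorname{sgn}(x\cdot\nu)$ in $L^1_{\rm loc}$ for some unit vector $\nu$ and some sequence $R_k\to\infty$. Then $u$ is 1D.*

**Theorem B.** *There is $\eta(n,s)>0$ with the following property. Let*

* *$n_*=8$ if $K$ is in (R), or in (S) with $\|a-1\|_\infty\le\eta(n,s)$;*
* *$n_*=4$ if $K$ is any other kernel in (S) with $a\in C^\infty$.*

*Then:*

1. *If $n\le n_*-1$, every minimizer is 1D.*
2. *If $n\le n_*$, every solution such that*
$$\partial_nu\ge0,\qquad \lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\quad\text{for each }x' \tag{2}$$
*is 1D.*

### Previous results

For the Laplacian these statements are Savin's theorem [19]. Recent preprints remove the limit condition in that local setting; see for example [6] for $n=4$. Chen, Lan and Liu [7] treat the local anisotropic equation in $\mathbb R^4$ under (2).

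For $L=(-\Delta)^s$ with $s\ge\frac12$, Theorems A and B are due to Savin [20], whose proofs use the Caffarelli–Silvestre extension. For this operator the limit condition is unnecessary when $n=3$ (Cabré–Cinti [5]) and when $n=4$, $s=\frac12$ (Figalli–Serra [13]).

For general kernels much less was known. Hamel, Ros-Oton, Sire and Valdinoci [15] proved symmetry in the plane for compactly supported kernels; see also Fazly–Sire [11]. Such energy-growth methods are confined to low dimensions. Dipierro, Serra and Valdinoci [9] proved that asymptotically flat solutions are 1D for a class of anisotropic stable operators in the complementary range $s<\frac12$.

To my knowledge, Theorems A and B were open in every dimension $n\ge4$ for the kernels above, except for the fractional Laplacian and its linear images. We keep the limit condition in (2), and we do not treat kernels that are neither radial nor homogeneous.

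### Method

We adapt the purely nonlocal improvement of flatness that Ros-Oton and Weidner [17] developed for the one-phase free boundary problem. Three ingredients come from there:

* barriers obtained by deforming the argument of the direction-dependent 1D solution;
* an integral estimate showing that tails are *linear* in the displacement, here (7);
* a shear that removes the oblique direction created by the anisotropy.

Related barriers and multiscale trapping appear in [9].

The compactness in [17] and [9] comes from a partial Harnack inequality proved with barriers. That route is not available here, because the linearized equation is of second order. Instead we measure flatness uniformly over all centres and blow up at a Pólya peak of this quantity. This gives compactness and tail control at the same time. The resulting power decay of flatness allows us to finish by the sliding method [4], as in [9].

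## 2. Preliminaries

Write $\langle t\rangle=(1+|t|^2)^{1/2}$, $\delta_yu(x)=u(x+y)-u(x)$ and
$$e(u)=\tfrac14\int(\delta_yu)^2K(y)\,dy+W(u).$$
Fix $\delta\in(0,\frac14)$ and $\kappa>0$ such that $W''\ge\kappa$ on the two *wells* $[-1,-1+3\delta]$ and $[1-3\delta,1]$.

In both classes $K(r\theta)=a(\theta)\beta(r)r^{-n-1}$, with $a\equiv1$ in (R) and $\beta=r^{1-2s}$ in (S). For $R\ge1$ put
$$m(R)=1\quad (s>\tfrac12),\qquad m(R)=1+\int_1^R\beta(r)\frac{dr}r\asymp1+\log R\quad(s=\tfrac12).$$
Then
$$\int\min\{|y|^2,|y|,R\}K\le Cm(R),\qquad \int\min\Big\{1,\frac{|y|^2}{R^2}\Big\}K\le CR^{-2s}=o\Big(\frac{m(R)}R\Big). \tag{3}$$

Let $h(p)=|p|$ in (R) and $h(p)=(\int_{S^{n-1}}|p\cdot\theta|^{2s}a\,d\theta)^{1/(2s)}$ in (S). In (S), the Hessian of $h^{2s}$ is
$$2s(2s-1)\int_{S^{n-1}}|p\cdot\theta|^{2s-2}\,\theta\otimes\theta\,a\quad(s>\tfrac12),\qquad \frac2{|p|}\int_{S^{n-1}\cap p^\perp}\theta\otimes\theta\,a\quad(s=\tfrac12).$$
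Thus $h$ is a norm, $h\in C^2(\mathbb R^n\setminus\{0\})$, and $D^2h(p)>0$ on $p^\perp$. It is smooth if $a$ is, and the map $a\mapsto h$ is continuous from $C^0$ to $C^2(S^{n-1})$.

Define $L_p$ by $L[f(p\cdot x)]=(L_pf)(p\cdot x)$. Its kernel is the image of $K\,dy$ under $y\mapsto p\cdot y$, and **it depends only on $h(p)$**. This is clear in (R), and in (S) the kernel is $\frac12h(p)^{2s}|\tau|^{-1-2s}$. For $h(p)=1$ we call it $J$. It satisfies $\int\min(1,\tau^2)J<\infty$ and $J\le C|\tau|^{-1-2s}$ for large $|\tau|$.

**Lemma 1.** *Solutions are smooth, and each derivative is bounded by a constant independent of the solution.*

*Proof.* Under (O2), $\|K\|_1u+W'(u)=K*u$. The left side is a smoothly invertible function of $u$, and convolution with $K$ gains one derivative. Iterate.

Otherwise $K\ge c|y|^{-n-2\sigma}$ in some $B_{r_0}$. For $t\le1$, split off the part of this minorant in $|y|<r_0t^{1/(2\sigma)}$. The kernel $P_t$ of $e^{-tL}$ is then a probability measure convolved with the $t^{1/(2\sigma)}$-dilate of a fixed Schwartz density. Hence $\|\nabla P_t\|_1\le C\max(1,t^{-1/(2\sigma)})$ for all $t>0$.

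So $G=\int_0^\infty e^{-t}P_t\,dt$ satisfies $\|\delta_yG\|_1\le C|y|^\gamma$ for some $\gamma>0$. Bootstrap in Hölder spaces, using $u=G*(u-W'(u))$. ∎

**Lemma 2.**

(a) *If $w\in C_b^2$ and $Lw+\kappa w\le0$ on $\{w>0\}$, then $w\le0$.*

(b) *Let $u,v$ be solutions. If $u(x)$ and $v(x)$ lie in the same well whenever $u(x)>v(x)$, then $u\le v$.*

(c) *Two ordered solutions that agree at one point coincide.*

*Proof.* If $w(x_i)\to\sup w>0$, then $\liminf Lw(x_i)\ge0$ by Fatou's lemma. This proves (a), and (b) is (a) applied to $u-v$. In (c), the equation at a contact point forces equality in a ball of fixed radius around it. ∎

We often use submodularity:
$$\mathcal E(v\wedge w,B)+\mathcal E(v\vee w,B)\le\mathcal E(v,B)+\mathcal E(w,B). \tag{4}$$

**Lemma 3.** (a) *Minimizers satisfy $\mathcal E(u,B_R)\le CR^{n-1}m(R)$ for $R\ge1$.* (b) *Solutions satisfying (2) are minimizers.*

Part (b) is the analogue of a result in [1].

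*Proof.* (a) Let $w$ be radial and 1-Lipschitz, equal to $-1$ in $B_R$ and to $1$ outside $B=B_{R+2}$. Minimality, (4) and (3) give
$$\mathcal E(u\vee w,B)\le\mathcal E(w,B)\le CR^{n-1}m(R).$$
Since $u\vee w=u$ in $B_R$, this bounds everything except the interaction of $B_R$ with $B_R^c$. That term is bounded using $|\delta_yu|\le C\min(1,|y|)$ and (3).

(b) Let $v$ be a competitor in $B$, with finite energy and, by truncation, $|v|\le1$. Put $u^t=u(\cdot+te_n)$ and $F(t)=\mathcal E(v\wedge u^t,B)$. For $0\le t<t'$, the function $z=(v\wedge u^{t'}-u^t)_+$ vanishes outside $B$ and is at most $C(t'-t)$. Since $u^t$ solves (1),
$$\mathcal E(u^t+z,B)-\mathcal E(u^t,B)\ge\int_B\big(W(u^t+z)-W(u^t)-W'(u^t)z\big)\ge-C_B(t'-t)^2.$$
Applying (4) to $v\wedge u^{t'}$ and $u^t$ gives $F(t)\le F(t')+C_B(t'-t)^2$. By subdivision, $F$ is nondecreasing.

Also $F(t)\le\mathcal E(v,B)+\mathcal E(u^t,B)$, and the last term tends to $0$ as $t\to\infty$. So $\mathcal E(v\wedge u,B)\le\mathcal E(v,B)$. Symmetrically, taking the maximum with $u$ does not increase the energy of a competitor. Apply this to $v\wedge u$. ∎

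Layer solutions are known in many cases [2, 3, 8]. We give a proof that covers both of our classes.

**Lemma 4.** *There is a strictly increasing $\phi$ with $\phi(\pm\infty)=\pm1$ such that $\phi(p\cdot x)$ is a solution whenever $h(p)=1$. For $\frac12\le h(p)\le2$, $r\ge1$ and any measurable $q$,*
$$\phi'(t)+|\phi''(t)|\le C\langle t\rangle^{-1-2s}, \tag{5}$$
$$|L_p\phi(t)+W'(\phi(t))|\le C|h(p)-1|\,\langle t\rangle^{-1}, \tag{6}$$
$$\int_{r<|y|<2r}\big|\phi(t+p\cdot y+q(y))-\phi(t+p\cdot y)\big|K\,dy\le Cr^{-1-2s}\sup_{B_{2r}}|q|. \tag{7}$$

*Proof. Existence.* Use the one-dimensional energy with kernel $J$. Among $v:\mathbb R\to[-1,1]$ with $v=\operatorname{sgn}$ outside $(-T,T)$, minimize
$$\mathcal E(v,(-T,T))+T^{-1/2}\int(\operatorname{sgn}t-v)\tanh t\,dt.$$
For singular kernels a minimizer exists by the compact embedding of $H^\sigma$ in $L^2$. Under (O2) it exists by weak lower semicontinuity, since $\frac12\|J\|_1v^2+W(v)$ is convex and convolution with $J$ is compact on $L^2(-T,T)$.

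For $\tau>0$, compare $v$ with $v\wedge v(\cdot+\tau)$, and compare $v(\cdot+\tau)$ with $v\vee v(\cdot+\tau)$ in the translated problem. Adding and using (4),
$$\int\big(\tanh(t+\tau)-\tanh t\big)\big(v(t)-v(t+\tau)\big)_+dt\le0.$$
So $v$ is nondecreasing. The minimum is at most $Cm(T)$, so $v$ changes sign at a point $z$ with $|z|\le CT^{1/2}m(T)=o(T)$.

Truncated variations give $|L_pv+W'(v)|\le T^{-1/2}$ in $(-T,T)$, in distributions, where $h(p)=1$. The comparison in Lemma 3(a) gives $\int_{z-R}^{z+R}W(v)\le Cm(R)+CRT^{-1/2}$ for fixed $R$ and large $T$.

By Helly's theorem, $v(z+\cdot)$ subconverges to a nondecreasing solution $\phi$ with $t\phi(t)\ge0$ and $\int_{-R}^RW(\phi)=o(R)$. Hence $\phi(\pm\infty)=\pm1$. By Lemmas 1 and 2(c), $\phi$ is smooth and strictly increasing.

*Proof of (5).* Let $\psi(t)=\langle t/T\rangle^{-1-2s}$ and $h(p)=1$. Splitting the integral at $|\tau|=(T+|t|)/2$ gives $|L_p\psi|\le CT^{-2s}\psi\le\frac\kappa2\psi$ for large $T$.

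Suppose $w\in C_b^2$ satisfies $L_pw+W''(\phi)w\le C\psi$. Since $W''(\phi)\ge\kappa$ outside a compact interval, Lemma 2(a) applies to $w-M\psi$ for large $M$, and $w\le M\psi$. Apply this first to $\phi'$. Then apply it to $\pm\phi''$, for which the right side is $\mp W'''(\phi)\phi'^2$.

*Proof of (6).* The derivative of $L_p\phi(t)$ with respect to $\rho=h(p)$ is
$$-\tfrac12\int\big(\phi'(t+\rho\tau)-\phi'(t-\rho\tau)\big)\tau J(\tau)\,d\tau.$$
The range $|\tau|\le C+|t|/4$ contributes $O(\langle t\rangle^{1-4s})$ by (5). On the rest, $|\tau|J\le C\langle t\rangle^{-2s}$ and $\int\phi'=2$. Both exponents are at most $-1$.

*Proof of (7).* Let $b=\sup_{B_{2r}}|q|$. The difference is at most $\phi(t+p\cdot y+b)-\phi(t+p\cdot y-b)$, whose integral along each line parallel to $p$ is $4b/|p|$. Now use $K\le Cr^{-n-2s}$. ∎

## 3. Uniformly flat solutions are one-dimensional

In this section $u$ is any solution. Call a point *high* if $u>1-\delta$ there, and *low* if $u<-1+\delta$. Let $\Sigma=\{|u|\le1-\delta\}$.

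For $x\in\Sigma$, let $b(x,r)\in[0,1]$ be the least $b$ for which there is a unit vector $\nu$ such that
$$y\in B_r(x)\text{ is high if }(y-x)\cdot\nu>br,\text{ and low if }(y-x)\cdot\nu<-br.$$
For integers $i\ge0$, let $\nu(x,i)$ be an optimal vector for $r=2^i$, and set $b_i=\sup_{x\in\Sigma}b(x,2^i)$.

**Proposition 5.** *If $\Sigma\ne\emptyset$ and $b_i\to0$, then $u$ is 1D.*

Assume these hypotheses for the rest of the section. Then $u$ has a zero, so $b_0>0$. Moreover
$$|\nu(x,i)-\nu(\bar x,i+1)|\le16(b_i+b_{i+1})\qquad(x,\bar x\in\Sigma,\ |x-\bar x|\le2^i). \tag{8}$$
Otherwise, calling the two vectors $\nu$ and $\bar\nu$, the point $x+2^{i-1}(\nu-\bar\nu)/|\nu-\bar\nu|$ would be both high and low.

Call $j$ a *peak* if $b_i\le2^{|i-j|/4}b_j$ for all $i\ge0$.

**Lemma 6 (improvement of flatness).** *There are only finitely many peaks.*

*Proof.* Suppose that $j_k\to\infty$ are peaks. Put
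$$R=2^{j_k},\qquad \varepsilon=b_{j_k},\qquad \lambda=\varepsilon\,m(R)/R,\qquad X=x/R.$$
Then $\varepsilon\to0$. The peak property gives $\varepsilon\ge b_0R^{-1/4}$, so $\varepsilon R\to\infty$. After a translation depending on $k$, we have $0\in\Sigma$ and $b(0,R)\ge\varepsilon/2$. Let $\nu_k=\nu(0,j_k)$. We pass to subsequences freely.

**Step 1: normalization.** Let $S_k$ be a linear map sending $e_1,\dots,e_{n-1}$ to an orthonormal basis of $\nu_k^\perp$ and $e_n$ to $\nabla h(\nu_k)$. The maps $S_k^{\pm1}$ are bounded, and $S_k^T\nu_k=h(\nu_k)e_n$.

Replace $u$ by $u\circ S_k$, $K$ by $K_k=|\det S_k|K\circ S_k$, and $h$ by $h_k=h\circ S_k^{-T}$. The profile $\phi$ is unchanged, (3), (6) and (7) hold uniformly in $k$, and
$$h_k(e_n)=1,\qquad\nabla h_k(e_n)=e_n. \tag{9}$$
In (R), $K_k=K=:K_\infty$. In (S), the angular parts $a_k$ converge uniformly to a continuous $a_\infty>0$, which defines $K_\infty$.

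**Step 2: compactness.** Sum (8) over the scales above $R$, using the peak property. A point is then high if $X_n>C\varepsilon\langle X\rangle^{5/4}$, and low if $X_n<-C\varepsilon\langle X\rangle^{5/4}$. For $|X|\le1/\varepsilon$ we have $\varepsilon|X_n|^{5/4}\le\varepsilon^{3/4}|X_n|$. So in that ball, points are
$$\text{high if }X_n>C_1\varepsilon\langle X'\rangle^{5/4},\qquad\text{low if }X_n<-C_1\varepsilon\langle X'\rangle^{5/4}. \tag{10}$$

Next let $x,\bar x\in\Sigma\cap B_{MR}$, and let $i\ge0$ be minimal with $|x-\bar x|<2^i$. In the original coordinates, chaining (8) gives $|\nu(x,i)-\nu_k|+b_i\le C_M\varepsilon2^{|i-j_k|/4}$. Consequently
$$|X_n-\bar X_n|\le C_M\,\varepsilon\,\big(|X-\bar X|+R^{-1}\big)^{3/4}.$$
By (10), every vertical line over a bounded set meets $\Sigma$ at height $X_n=O(\varepsilon)$.

Apply Arzelà–Ascoli to these heights divided by $\varepsilon$. We obtain a continuous $f:\mathbb R^{n-1}\to\mathbb R$ with $f(0)=0$ and $|f|\le C_1\langle X'\rangle^{5/4}$. For $X'$ in a compact set and $|X|\le1/\varepsilon$, points are
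$$\text{high if }X_n>\varepsilon(f(X')+o(1)),\qquad\text{low if }X_n<\varepsilon(f(X')-o(1)). \tag{11}$$

We will show that $\operatorname{tr}(AD^2f)=0$ in the viscosity sense. Here $A=I$ in (R), while in (S)
$$A=\int_{S^{n-1}}\theta'\otimes\theta'\,|\theta_n|^{2s-2}a_\infty\quad(s>\tfrac12),\qquad A=\int_{S^{n-2}}\theta'\otimes\theta'\,a_\infty(\theta',0)\quad(s=\tfrac12).$$
In every case $A$ is positive definite.

**Step 3: the barrier.** Suppose that a smooth $g$ touches $f$ from below at $X_0'$, and that $\operatorname{tr}(AD^2g)>0$ on the closure of a ball $U$ centred at $X'_0$. Modifying $g$ and shrinking $U$, we may assume that $g<f$ away from $X'_0$, and that $g=-2C_1\langle X'\rangle^{5/4}$ outside a compact set.

Cut $g$ off between $|X'|=1/\varepsilon$ and $|X'|=2/\varepsilon$ to obtain $g_k$. Then $|D^lg_k|\le C\langle X'\rangle^{5/4-l}$ for $l\le3$, and $\varepsilon|\nabla g_k|\le C\varepsilon^{3/4}$. Fix $\psi\in C_c^\infty(\mathbb R)$ with $\psi(z)=z$ on $[-1,1]$. For $|\alpha|\le1$ define
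$$z=X_n-\varepsilon(g_k(X')+\alpha),\qquad N(X')=\frac1{h_k(\nabla z)}-1,$$
$$d=z+\psi(z)N,\qquad \Phi_\alpha(x)=\phi\big(R\,d(x/R)\big).$$
By (9), $\|N\|_{C^2}\le C\varepsilon^{3/2}$. Since $h_k((1+N)\nabla z)=1$, it follows that
$$\|d-z\|_{C^2(\mathbb R^n)}\le C\varepsilon^{3/2},\qquad \tfrac12\le d/z\le2,\qquad|h_k(\nabla d)-1|\le C\varepsilon^{3/2}|d|. \tag{12}$$

Let $\mathcal R=L\Phi_\alpha+W'(\Phi_\alpha)$ and $t=Rd(X)$. We claim that, uniformly in $\alpha$ and for large $k$:

* **(i)** $|\mathcal R|\le C_2\lambda$ everywhere;
* **(ii)** $\mathcal R\ge-o(\lambda)$ where $X'\in U$;
* **(iii)** for each $T$ there is $c_T>0$ with $\mathcal R\ge c_T\lambda$ where $X'\in U$ and $|t|\le T$.

Fix $x$. Put $p=\nabla d(X)=e_n+O(\varepsilon^{3/4})$ and $q(y)=Rd(X+y/R)-t-p\cdot y$. Then
$$\mathcal R=\big[L_p\phi(t)+W'(\phi(t))\big]+\mathcal I,\qquad \mathcal I=\int\big[\phi(t+p\cdot y)-\phi(t+p\cdot y+q)\big]K_k\,dy.$$
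By (6) and (12), the first bracket is $O(\varepsilon^{3/2}/R)=o(\lambda)$. The bounds on $D^2g_k$ and (12) give
$$|q(y)|\le C\varepsilon R\min\{|y/R|^2,\,|y/R|^{5/4}\}.$$
The ball $|y|\le1$ contributes $O(\varepsilon/R)$ to $\mathcal I$. By (7),
$$\text{the shell }r<|y|<2r\text{ contributes }O\big(r^{1-2s}\varepsilon/R\big)\quad\text{for }1\le r\le R. \tag{13}$$
Again by (7), the whole tail $|y|>R$ contributes $O(\varepsilon R^{-2s})=o(\lambda)$. Summing proves (i).

Now let $X'\in U$ and $Q(y')=y'\cdot D^2g(X')y'$. Then
$$q(y)=-\frac\varepsilon{2R}\Big[Q(y')+O\big((\varepsilon^{1/2}+|y|/R)|y|^2\big)\Big]. \tag{14}$$

*Case $s>\frac12$.* Linearize on $|y|\le M$, use (13) outside, and let $M\to\infty$. Uniformly in $t$,
$$\mathcal I/\lambda=\tfrac12\int\phi'(t+y_n)Q(y')K_\infty(y)\,dy+o(1)=\gamma(t)\operatorname{tr}(AD^2g(X'))+o(1),$$
where $\gamma$ is continuous and positive. In (R) the second equality follows from rotational symmetry in $y'$. In (S) it follows from polar coordinates and evenness, with $\gamma(t)=\frac14\int\phi'(t+\tau)|\tau|^{1-2s}d\tau$. This proves (ii) and (iii).

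*Case $s=\frac12$.* Put $\ell_\vartheta(\theta)=p\cdot\theta+\vartheta q(r\theta)/r$. In polar coordinates,
$$\mathcal I=\frac\varepsilon R\Big[\int_1^R\Theta(r)\beta(r)\frac{dr}r+O(1)\Big],$$
$$\Theta(r)=\int_0^1\!\!\int_{S^{n-1}}r\phi'\big(t+r\ell_\vartheta(\theta)\big)\,\frac{-Rq(r\theta)}{\varepsilon r^2}\,a_k(\theta)\,d\theta\,d\vartheta.$$
Since $|\nabla q|\le C\varepsilon^{3/4}$, we have $\ell_\vartheta\to\theta_n$ in $C^1(S^{n-1})$, uniformly in all parameters.

Consider $M\langle t\rangle\le r\le R/M$, and let $M,k\to\infty$. The measures $r\phi'(t+r\ell_\vartheta)\,d\theta$ converge to twice the surface measure of the equator. Indeed, away from the equator their densities tend to zero by (5). Near it, use $\ell_\vartheta$ as a coordinate along meridians and $\int\phi'=2$.

By (14), in this range $\Theta(r)-\int_{S^{n-2}}Q\,a_\infty\to0$ uniformly. So we can fix $M$ such that $\Theta\ge c>0$ there for large $k$.

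For $r\le|t|/4$, (5) gives $|\Theta|\le Cr/t^2$, which contributes $O(1)$ to the bracket. The remaining radii in $[1,R]$ lie in $O(\log M)$ dyadic shells, to which (13) applies. Therefore
$$\mathcal I\ge\frac\varepsilon R\Big(c\log_+\frac R{M^2\langle t\rangle}-C_M\Big).$$
Since $\lambda\asymp\varepsilon R^{-1}\log R$, this proves (ii) and (iii).

**Step 4: comparison.** Let $U'$ be the ball concentric with $U$ of half the radius. Choose $\alpha_0\in(0,1)$ with $2\alpha_0\le C_1$ and $g+2\alpha_0\le f$ outside $U'$. Let $|\alpha|\le\alpha_0$ and $|X|\le1/\varepsilon$. For large $k$,
$$\text{if }x\text{ is not low, and either }X'\notin U'\text{ or }\alpha=-\alpha_0,\text{ then }\Phi_\alpha(x)\ge1-\delta. \tag{15}$$
Indeed, (10) and (11) give $z\ge\varepsilon\alpha_0/2$ at such a point, and $\varepsilon R\to\infty$.

Choose $T$ such that $|\phi(t)|\le1-\delta/2$ implies $|t|\le T$. Choose $0<\omega_0<\omega_1$ with $\omega_0\max_{[-1,1]}|W''|<c_T$ and $\kappa\omega_1>C_2$. Let $\omega(X')\ge\omega_0$ be smooth, equal to $\omega_0$ on $U'$ and to $\omega_1$ outside $U$. Let $\chi\ge0$ be smooth, equal to $0$ on $B_{1/2}$ and to $3$ outside $B_1$. Put
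$$\eta(x)=\lambda\,\omega(X')+\chi(\varepsilon X),\qquad \mathcal M(\alpha)=\sup_{\mathbb R^n}\,(u-\Phi_\alpha-\eta).$$
By (3), $|L\eta|\le C\lambda R^{-2s}+C(\varepsilon/R)^{2s}=o(\lambda)$.

Suppose $\mathcal M(\alpha)\ge0$. The supremum is attained at a point $x$ with $|X|<1/\varepsilon$. There $L(u-\Phi_\alpha-\eta)\ge0$, so
$$\mathcal R+W'(u)-W'(\Phi_\alpha)\le o(\lambda). \tag{16}$$
If $x$ is low or $\Phi_\alpha(x)\ge1-\delta$, then $u(x)$ and $\Phi_\alpha(x)$ lie in the same well. Hence $W'(u)-W'(\Phi_\alpha)\ge\kappa\lambda\omega(X')$. Then (16) contradicts (i) if $X'\notin U$, and (ii) if $X'\in U$.

So $x$ is not low and $\Phi_\alpha(x)<1-\delta$. By (15), $X'\in U'$ and $\alpha\ne-\alpha_0$. In particular $\mathcal M(-\alpha_0)<0$.

Suppose now that $\mathcal M(\alpha)=0$. By (10) and $\Phi_\alpha(x)<1-\delta$ we have $|X_n|\le C\varepsilon$. Thus $u(x)-\Phi_\alpha(x)=\lambda\omega_0$, and so $|t|\le T$. Now (16) contradicts (iii) and the choice of $\omega_0$.

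Since $\mathcal M$ is continuous, we conclude that $\mathcal M(\alpha_0)<0$. But the point $X=(X_0',\varepsilon(f(X'_0)+\alpha_0/2))$ is high by (11), while $\Phi_{\alpha_0}+\eta\to-1$ there. This contradiction shows that $f$ is a supersolution. The same argument for $-u(-x)$, with potential $W(-\,\cdot)$, shows that it is a subsolution.

**Step 5: conclusion.** By Liouville's theorem and $|f|\le C_1\langle X'\rangle^{5/4}$, the function $f$ is linear. Then (11) gives $b(0,R)=o(\varepsilon)$, contradicting $b(0,R)\ge\varepsilon/2$. ∎

*Proof of Proposition 5.* Given $i$, let $j$ maximize $b_j2^{-|j-i|/4}$. By the triangle inequality $j$ is a peak, so $j$ is bounded independently of $i$. Hence $b_i\le C2^{-i/4}$.

By (8), $\nu(x,i)$ converges to a vector $\nu$ independent of $x\in\Sigma$, and $|\nu(x,i)-\nu|\le C2^{-i/4}$. So for every $x\in\Sigma$,
$$x+y\text{ is high if }y\cdot\nu>C\langle y\rangle^{3/4},\text{ and low if }y\cdot\nu<-C\langle y\rangle^{3/4}.$$

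Fix $\xi$ with $\xi\cdot\nu>0$. For any $x$, the point $x-t\xi$ is low for large $t$. If $x$ is not low, then $x-t_1\xi\in\Sigma$ for some $t_1\ge0$. Hence there is $t_0$ such that
$$x\text{ not low},\ t\ge t_0\quad\Longrightarrow\quad x+t\xi\text{ high}. \tag{17}$$
By Lemma 2(b), $u\le u_t:=u(\cdot+t\xi)$ for $t\ge t_0$. Let $t_*\ge0$ be minimal such that $u\le u_t$ for all $t\ge t_*$. Suppose $t_*>0$, and let $S=\{|u|\le1-2\delta\}$.

If $\inf_S(u_{t_*}-u)=0$, translate along a minimizing sequence. By Lemmas 1 and 2(c), we obtain a $t_*\xi$-periodic limit $\bar u$ with $|\bar u(0)|\le1-2\delta$. But (17) gives $\bar u(t\xi)\ge1-\delta$ for $t\ge t_0$, a contradiction.

So the infimum is positive. For $t$ slightly below $t_*$ we then have $u\le u_t$ on $S$, and $u-\delta\le u_t$ everywhere. Lemma 2(b) gives $u\le u_t$, contradicting the choice of $t_*$.

Thus $\partial_\xi u\ge0$ whenever $\xi\cdot\nu>0$. By continuity, $\partial_\xi u=0$ for $\xi\perp\nu$. ∎

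## 4. Blow-downs of minimizers

For the fractional Laplacian, the results of this section are due to Savin and Valdinoci [21]. For integrable kernels, the Γ-limit is due to Alberti and Bellettini [2]. We prove what we need for our classes; the proof of Lemma 7 follows the scheme of [21].

Fix an integrable, radially nonincreasing minorant $K_1\le K$. Take $K_1=c\mathbf 1_{B_{r_0}}$ if $s>\frac12$, and $K_1=c\langle y\rangle^{-n-1}$ if $s=\frac12$.

**Lemma 7.** *If $u$ is a minimizer and $u(0)\ge-1+\delta$, then*
$$V(R):=R^{-n}|\{u>-1+\delta/2\}\cap B_R|\ge c\qquad(R\ge1).$$
*The symmetric statement holds at the other well.*

*Proof.* Lemma 1 gives the claim for bounded $R$. Let $\psi$ be smooth and nondecreasing, with $\psi(t)=|t|^{-2s}$ for $t\le-1$ and $\psi=2$ on $[0,\infty)$. For $r\ge T\ge1$ put
$$w(x)=-1+\psi\Big(\frac{|x|^2-r^2}{rT}\Big).$$
For $x\in B_r$ and $\ell=T+r-|x|$, we have $1+w(x)\asymp(T/\ell)^{2s}$, and $|D^2w|\le C\ell^{-2}$ in $B_{\ell/2}(x)$. By (3), we can fix $T$ so that $|Lw|\le\kappa(1+w)$ in $B_r$.

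Let $z=(u-w)_+$, which vanishes outside $B_r$. Minimality and (4) give $\mathcal E(w+z,B_r)\le\mathcal E(w,B_r)$, that is,
$$\tfrac14\iint(\delta_yz)^2K+\int\big(W(w+z)-W(w)+zLw\big)\le0.$$
Let $D=\{u>-1+\delta/2\}\cap B_r$. Outside $D$ the last integrand is at least $\frac\kappa2z^2$, by convexity in the well. On $D$ it is at least $-C(1+w)$. Thus
$$\iint(\delta_yz)^2K+\int_{D^c}z^2\le CG(r),\qquad G(r)=\int_D(1+w).$$
On $D\cap\{0<z\le\delta/4\}$ we have $1+w\ge\delta/4$. It follows that $|\{\delta/8<z\le\delta/4\}|\le CG(r)$. So $F=\{z>\delta/4\}$ satisfies $\iint_{F\times F^c}K_1(x-y)\le CG(r)$.

For large $R$ and $r\in[2R,4R]$, the set $F$ contains $D\cap B_R$. Put $\rho=V(R)^{1/n}R\ge c$. Riesz's rearrangement inequality gives
$$\iint_{F\times F^c}K_1\ge c\rho^{n-1}m(1+\rho)\ge cR^{n-1}m(R)\,V(R)^{1-\frac1{2n}}.$$
On the other hand, $\int_{2R}^{4R}G(r)\,dr\le Cm(R)R^nV(4R)$. Hence $V(4R)\ge cV(R)^{1-1/(2n)}$, and iteration keeps $V$ bounded below. ∎

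Let $P_h(E)$ be the measure $h(\nu_E)\,\mathcal H^{n-1}|_{\partial^*E}$. Call $E\subset\mathbb R^n$ *$h$-minimal* if it minimizes $P_h$ under compact perturbations. We write $\partial E$ for the support of this measure.

**Proposition 8.** *Let $u_k$ be minimizers and $R_k\to\infty$. A subsequence of $U_k(X)=u_k(R_kX)$ converges in $L^1_{\rm loc}$ to $\mathbf 1_E-\mathbf 1_{E^c}$, where $E$ is $h$-minimal. On compact sets disjoint from $\partial E$, eventually $U_k>1-\delta$ in $E$ and $U_k<-1+\delta$ in $E^c$.*

*Proof.* The last assertion follows from the convergence and Lemma 7. Write $R=R_k$, $u=u_k$, and
$$\mu_R(v)=\frac R{m(R)}\,e(v)(RX)\,dX.$$
By Lemma 3(a), we may assume that $\mu_R(u)\rightharpoonup\mu$.

**Compactness.** Let $\chi=\operatorname{sgn}u$, with $\operatorname{sgn}0=1$. Then $|u-\chi|^2\le CW(u)$ and $\int|\delta_y\chi|K_1\,dy\le Ce(u)$. So for each $M$ there is $r\le\sqrt R$ with
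$$r^{-n}\int_{r/2<|y|<r}\|\delta_y\chi\|_{L^1(B_{MR})}\,dy\le C_M\,rR^{n-1}.$$
For $s>\frac12$ take $r=r_0$. For $s=\frac12$ use the pigeonhole principle over dyadic $r\in[1,\sqrt R]$.

Mollify $\chi$ with a kernel supported in this annulus. The result $\tilde\chi$ satisfies $\|\tilde\chi-\chi\|_{L^1(B_{MR})}=o(R^n)$ and $\|\nabla\tilde\chi\|_{L^1(B_{MR})}\le C_MR^{n-1}$. Compactness in $BV$ gives a limit set $E$ of locally finite perimeter.

**Lower bound.** Let $T_\tau(b)=\phi(\phi^{-1}(b)+\tau)$, a homeomorphism of $[-1,1]$, and put $H_\tau(b)=\int_{-1}^b(r-T_\tau r)\,dr$. Then $|H_\tau'|\le C\min(1,|\tau|)$. Young's inequality for the mutually inverse maps $T_{\pm\tau}$ reads
$$\tfrac12(b-b')^2\ge H_\tau(b)+H_{-\tau}(b'),\qquad\text{with equality if }b'=T_\tau b.$$
Fix $p$ with $h(p)=1$. Integrating the equation for $\phi$ gives $W=-\frac12\int(H_{p\cdot y}+H_{-p\cdot y})K\,dy$. Insert both facts into $e(u)$ and integrate first in $x$. For $0\le\zeta\in C_c^\infty$,
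$$\int\zeta\,d\mu_R(u)\ge\frac1{2m(R)}\iint H_{p\cdot y}(U_k(X))\,R\big[\zeta(X+y/R)-\zeta(X)\big]K(y)\,dX\,dy. \tag{18}$$
Equality holds if $u=\phi(p\cdot x)$.

On the right, discard $|y|>R$ and replace $R[\cdots]$ by $y\cdot\nabla\zeta$. This costs $O(R^{1-2s}/m(R))=o(1)$. By (3), replacing $U_k$ by its limit also costs $o(1)$. So the right side tends to $-\int_EZ(p)\cdot\nabla\zeta$, where
$$Z(p)=-\lim_{R\to\infty}\frac1{2m(R)}\int_{|y|<R}H_{p\cdot y}(1)\,y\,K(y)\,dy.$$
For $s>\frac12$ this integral converges absolutely. For $s=\frac12$ we have $Z(p)=\int_{S^{n-1}}\operatorname{sgn}(p\cdot\theta)\,\theta\,a\,d\theta$, because $H_\tau(1)\to\mp2$ as $\tau\to\pm\infty$.

In both cases $Z$ is bounded. Moreover $c_*=Z(p)\cdot p$ is positive and independent of $p$: it equals $-\frac12\int\tau H_\tau(1)J\,d\tau$ or $\int|p\cdot\theta|a\,d\theta$, respectively.

Thus $\mu\ge Z(p)\cdot\nu_E\,\mathcal H^{n-1}|_{\partial^*E}$, where $\nu_E$ is the inner normal. Take a countable dense set of $p$, and at each point let $p\to\nu_E/h(\nu_E)$. This gives
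$$\mu\ge c_*P_h(E). \tag{19}$$

Write the energy density of $\phi(p\cdot x)$ as $e_*(p\cdot x)$. The function $e_*$ is independent of $p$, and $e_*\le C\langle t\rangle^{-2s}$ by (5). The equality case of (18) gives
$$\frac R{m(R)}\,e_*(R\tau)\,d\tau\rightharpoonup c_*\delta_0. \tag{20}$$

**Upper bound.** Let $F$ be a smooth bounded open set. Choose $d\in C^2$, constant outside a compact set, with $F=\{d>0\}$, $\partial F=\{d=0\}$ and $h(\nabla d)=1$ on $\partial F$. Put $v(x)=\phi(Rd(x/R))$ and $t=Rd(X)$.

For each $X$ there is $p$ with $h(p)=1$ and $|p-\nabla d(X)|\le C|d(X)|$. Then $q(y)=Rd(X+y/R)-t-p\cdot y$ satisfies $|q|\le C|y|\min\{1,(|t|+|y|)/R\}$, and
$$|e(v)(RX)-e_*(t)|\le C\int\min(1,|y|)\,|\phi(t+p\cdot y+q)-\phi(t+p\cdot y)|K\,dy.$$
Use (5) for $|y|\le\max(1,c|t|)$, then (7) up to $|y|=R$, and (3) beyond. The result is
$$R\,|e(v)(RX)-e_*(t)|\le C\langle t\rangle^{1-2s}\log\big(2+1/|d(X)|\big).$$
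After division by $m(R)$, this tends to $0$ in $L^1_{\rm loc}$. By (20) and the coarea formula,
$$\mu_R(v)\rightharpoonup c_*|\nabla d|^{-1}\mathcal H^{n-1}|_{\partial F}=c_*P_h(F). \tag{21}$$

**Minimality.** Fix $\rho>2$. For $r\in[\rho R,(\rho+1)R]$ let $\zeta_r(x)=\min\{1,(r+1-|x|)_+\}$ and $w=u+\zeta_r(v-u)$. Then
$$\delta_yw=\zeta_r\,\delta_yv+(1-\zeta_r)\,\delta_yu+\delta_y\zeta_r\;(v-u)(\cdot+y).$$
The functions $u,v,\zeta_r$ are uniformly bounded and Lipschitz. So minimality of $u$ gives
$$0\le\int\big(e(w)-e(u)\big)\le\int\zeta_r\big(e(v)-e(u)\big)+C\int|u-v|\,\Gamma_r,$$
$$\Gamma_r=\mathbf 1_{\{r<|x|<r+1\}}+\int\min(1,|y|)\,|\delta_y\zeta_r|\,K\,dy.$$
By (3), the average of $\Gamma_r$ over $r$ is at most $Cm(R)/R$. Let $\mathcal A=B_{\rho+2}\setminus B_{\rho-1}$. Outside $R\mathcal A$ only $|y|\ge R/2$ contributes, so $\Gamma_r$ has integral $O(R^{n-2s})$ there.

Average in $r$, divide by $R^{n-1}m(R)$, and use (19) and (21). With $\bar\zeta=\min\{1,(\rho+1-|X|)_+\}$,
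$$\int\bar\zeta\,dP_h(E)\le\int\bar\zeta\,dP_h(F)+C|(E\triangle F)\cap\mathcal A|.$$
By strict approximation and Reshetnyak's continuity theorem, this extends to all $F$ of locally finite perimeter. Taking $E\triangle F\Subset B_{\rho-1}$ shows that $E$ is $h$-minimal. ∎

## 5. Proofs of the theorems

We use the following known facts about $h$-minimal sets. Call $E$ *$\varepsilon$-flat in $B_r$* if, for some unit $\nu$, it lies between $\{x\cdot\nu>\varepsilon r\}$ and $\{x\cdot\nu>-\varepsilon r\}$ in $B_r$, up to null sets. Call $E$ *nontrivial* if $\partial E\neq\emptyset$.

* **(P1)** Both $E$ and $E^c$ have volume at least $cr^n$ in balls of radius $r$ centred on $\partial E$, and $\mathcal H^{n-1}(\partial E\setminus\partial^*E)=0$. Minimal sets are compact in $L^1_{\rm loc}$, with local Hausdorff convergence of boundaries. This remains true when $h_k\to h$ in $C^2(S^{n-1})$. See [14, 18].
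* **(P2)** There is $\varepsilon_0>0$ such that, if $0\in\partial E$ and $E$ is $\varepsilon_0$-flat in $B_1$, then $\partial E$ is a $C^{1,\gamma}$ graph with uniform bounds in a fixed smaller ball. The constants are uniform when $h_k\to h$ in $C^2$. See [10, 12]; flatness gives small excess by compactness. By scaling, *a minimal set with $0\in\partial E$ that is $\varepsilon_0$-flat in $B_r$ for a sequence $r\to\infty$ is a half-space.*
* **(P3)** Let $h$ be smooth. If $\partial E$ lies on one side of a hyperplane and touches it, then $\partial E$ contains it [24].
* **(P4)** Let $h$ be smooth. Bounded smooth solutions of the $h$-minimal graph equation satisfy interior gradient estimates [16, 22].
* **(P5)** Let $n_*=8$ for the Euclidean norm [14], and $n_*=4$ for general smooth $h$ [18, 23]. Nontrivial minimal sets in $\mathbb R^n$ are half-spaces if $n\le n_*-1$. Smooth entire minimal graphs in $\mathbb R^n$ are hyperplanes if $n\le n_*$.

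*Proof of Theorem A.* Clearly $\Sigma\ne\emptyset$. By Proposition 5, it suffices to show that $b_j\to0$. Otherwise there are $\varepsilon\in(0,\varepsilon_0)$, $x_i\in\Sigma$ and $j_i\to\infty$ with $b(x_i,2^{j_i})>\varepsilon$.

Fix $i$. By the hypothesis and Proposition 8, there are arbitrarily long runs of consecutive large $j$ with $b(x_i,2^j)\le\varepsilon$. After increasing $j_i$, we may therefore assume
$$b(x_i,2^{j_i})>\varepsilon,\qquad b(x_i,2^{j_i+l})\le\varepsilon\quad(1\le l\le i).$$
Apply Proposition 8 to $u(x_i+2^{j_i}X)$. The limit $E$ has $0\in\partial E$ and is $\varepsilon$-flat in $B_{2^l}$ for every $l\ge1$. By (P2) it is a half-space. Proposition 8 then gives $b(x_i,2^{j_i})\to0$ along a subsequence, a contradiction. ∎

The next lemma is classical for the Euclidean norm, and its case $n=4$ also appears in [7]. We derive it from (P1)–(P5).

**Lemma 9.** *Let $K$ and $n_*$ be as in Theorem B, and let $E\subset\mathbb R^n$ be a nontrivial $h$-minimal set. Suppose that $n\le n_*-1$, or that $n=n_*$ and $E+te_n\subset E$ for all $t>0$. Then $E$ is a half-space.*

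*Proof.* First let $h$ be Euclidean with $n_*=8$, or smooth with $n_*=4$. By (P5), only $n=n_*$ needs proof.

*A nontrivial minimal set containing a half-space is a half-space.* A blow-down $E_1$ of such a set contains a half-space $H$ with $0\in\partial H\cap\partial E_1$. By (P3), $\partial H\subset\partial E_1$. By (P1), the set $G=E_1\setminus H$ satisfies $P_h(E_1)=P_h(H)+P_h(G)$. Since $P_h(H\cup F)\le P_h(H)+P_h(F)$ for every $F$, the set $G$ is minimal.

Suppose that $G$ is not null. By (P3), a blow-down $G_1$ of it has $\partial H\subset\partial G_1$. Then $H\cup G_1$, a blow-down of $E_1$, has density one at almost every point of $\partial H$. This contradicts the density estimate for $E_1^c$ along $\partial H$. So $E_1=H$, and (P2) proves the claim.

*Reduction to a graph.* The limits of $E+te_n$ as $t\to\pm\infty$ are cylinders over minimal sets in $\mathbb R^{n-1}$. By (P5), each is trivial or a half-space. If one is a half-space, apply the claim to $E$ or $E^c$. Otherwise the limits are $\emptyset$ and $\mathbb R^n$. By (P1), $E$ is then the epigraph of a locally bounded $f\in BV_{\rm loc}$, which minimizes $\int\mathcal F(Df)$ with $\mathcal F(\xi)=h(-\xi,1)$.

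*Smoothness of $f$.* On a ball $B'$, approximate the trace of $f$ in $L^1$ by uniformly bounded smooth data. Let $f_j$ be the corresponding smooth solutions, which exist by the bounded slope condition. By (P4), they subconverge smoothly inside $B'$ to some $\tilde f$. Minimality of $f$ and the equation for $f_j$ give
$$\int_{B'}\Big[\mathcal F(Df)-\mathcal F(\nabla f_j)-\nabla\mathcal F(\nabla f_j)\cdot D(f-f_j)\Big]\le C\|f-f_j\|_{L^1(\partial B')}\to0.$$
Strict convexity gives $Df=\nabla\tilde f\,dx$. So $f$ is smooth, and it is affine by (P5).

*The nearly isotropic case.* If no $\eta(n,s)$ works, there are $a_k\to1$ uniformly and counterexamples $E_k$ with $0\in\partial E_k$. By (P2), after rescaling, $E_k$ is not $\varepsilon_0$-flat in $B_1$. The norms $h_k$ converge in $C^2$ to a multiple of the Euclidean norm. By (P1) and the Euclidean case, $E_k$ subconverges to a half-space, a contradiction. ∎

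*Proof of Theorem B.* By Lemma 3(b), $u$ is a minimizer in both cases. If $\Sigma=\emptyset$, Lemma 2(b) gives $u\equiv1$ or $u\equiv-1$.

Otherwise, Proposition 8 gives a blow-down $E$ of $u$ that is $h$-minimal, with $0\in\partial E$. Under (2), it also satisfies $E+te_n\subset E$ for $t>0$. By Lemma 9, $E$ is a half-space, and Theorem A applies. ∎
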